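# $O(n)$ model on the honeycomb lattice with open boundaries: proof of the finite-size formulae at the ordinary, special and anisotropic transitions

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the conformal finite-size expansion of the leading transfer matrix eigenvalues of the honeycomb $O(n)$ loop model on a strip. For ordinary boundaries the result holds on the whole critical line $0\le n\le2$. For special and mixed boundaries it holds in every sector when $0\le n\le1$, and in all but the lowest sectors up to $n=2$. We also treat the anisotropic special transitions and obtain their surface energy. No assumption is made about completeness of the Bethe ansatz, the location of the roots or the size of remainders.

## 1 Introduction

The critical line of the honeycomb $O(n)$ model was located by Nienhuis [1] and shown to be integrable by Baxter [2]. Batchelor and Suzuki [3] extended the solution to ordinary open boundaries. Yung and Batchelor [4,5] added special and mixed boundaries, and derived central charges and surface dimensions which matched and extended the field-theoretic predictions [6]. Dubail, Jacobsen and Saleur [7] later found a family of anisotropic special transitions and predicted their exponents.

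Three steps in [5] are unproved. The eigenvalue expression rests on a "doubling hypothesis". The roots of the leading eigenvalues are identified numerically. The Euler–Maclaurin series is truncated, although the discarded terms are not small (see [8]). Later work supplies an algebraic Bethe ansatz [9], operator identities [10], the fusion hierarchy [11] and other derivations of finite-size corrections [8,12]. As far as we know, none of it identifies the leading eigenvalue of this model or bounds the remainder.

Rigorous exponents have been available at isolated values of $n$. At $n=1$ there are the Ising and percolation results [13], and at $n=2$ a free-field limit [14]. At $n=0$ the bulk and adsorption thresholds are known [15,16], and the strip-crossing exponent for neutral walls was recently obtained [17]. The recent proofs of conformal invariance over a range of parameters [18] concern the six-vertex and random-cluster models. Here we prove the finite-size formulae for the honeycomb model on intervals of $n$, and extend them to the boundaries of [7].

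Consider a strip of $N$ vertical zigzag chains. A visited bulk vertex has weight 1, an empty one has weight $t$, and a loop has weight $n$, where
$$n=-2\cos4\lambda,\qquad t=2\cos\lambda,\qquad \pi g=2\pi-4\lambda,\qquad \mu=\lambda/2. \tag{1.1}$$
The critical branch is $\pi/8\le\lambda\le\pi/4$ and the dense branch is $\pi/4\le\lambda\le3\pi/8$.

Each boundary carries a parameter $\alpha$. Put
$$n_1=-\frac{\sin(2\alpha+4\lambda)}{\sin2\alpha},\qquad t_\alpha=\frac{\sin\alpha}{\sin(\alpha-\lambda)},\qquad r_\alpha=\frac{\sin(\alpha+\lambda)}{\sin(\alpha-\lambda)}. \tag{1.2}$$
Loops touching the boundary come in two colours, with fugacities $n_1$ and $n_2=n-n_1$. A two-valent boundary vertex has weight $t_\alpha$ if empty, 1 if visited by colour 1, and $r_\alpha$ if visited by colour 2.

The values $\alpha=2\lambda$ and $\alpha=2\lambda+\pi/2$ give $n_2=0$, and there we drop the colours. These are the ordinary (O) and special (Sp) boundaries of [5]. The left boundary will always be O or Sp. For $n\le1$, the interval
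$$\pi-2\lambda\le\alpha_r\le\pi/2+2\lambda \tag{1.3}$$
gives the anisotropic special transitions on the right, with $n_1$ running from 0 to $n$.

Let $\Lambda_\ell$ be the spectral radius of the transfer matrix $T$ for one vertical period, with $\ell$ lines of colour 1 running along the strip. Set $\zeta=2/\sqrt3$ and
$$c=1-\frac{6(g-1)^2}{g},\qquad h_{p,q}=\frac{(gp-q)^2-(g-1)^2}{4g},\qquad q=1+\frac2\pi(\alpha_l+\alpha_r-4\lambda). \tag{1.4}$$
Thus $q=1,2,3$ for O–O, Sp–O and Sp–Sp boundaries.

**Theorem.** *Fix $\ell$. For some $\delta>0$,*
$$-\log\Lambda_\ell=Nf_\infty+f_S(\alpha_l)+f_S(\alpha_r)-\frac{\pi\zeta}{24N}\bigl(c-24h_{\ell+1,q}\bigr)+O(N^{-1-\delta}), \tag{1.5}$$
*with $f_\infty$ and $f_S$ given by (4.7) and (4.8), in each of the following cases.*

*(a) O–O boundaries on either branch, and Sp–O or Sp–Sp boundaries on the critical branch, whenever $q\le g(\ell+\frac32)$.*

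*(b) The boundaries (1.3), with $\pi/8\le\lambda\le\pi/6$ and $\ell\ge1$.*

*(c) The boundaries (1.3), with $\pi/8\le\lambda<\pi/6$ and $\ell=0$, where $\alpha_r$ is replaced by $\pi-\alpha_r$ in the definition of $q$. For Sp–Sp boundaries $\lambda=\pi/6$ is also allowed.*

For $0\le n\le1$ on the critical branch this gives all the universal quantities of [5]. Defining $X_\ell$ by $\log(\Lambda_0/\Lambda_\ell)=\pi\zeta X_\ell/N+o(1/N)$, we have for $\ell\ge1$
$$c^{\rm O-O}=c^{\rm Sp-Sp}=c,\qquad c^{\rm Sp-O}=c-24h_{1,2},$$
$$X_\ell^{\rm O-O}=h_{\ell+1,1},\qquad X_\ell^{\rm Sp-O}=h_{\ell+1,2}-h_{1,2},\qquad X_\ell^{\rm Sp-Sp}=h_{\ell+1,3}. \tag{1.6}$$

The proof has three steps. (I) Every eigenvalue has the Bethe form (Section 2). (II) The leading eigenvalue has consecutive quantum numbers (Section 3). (III) Any solution with these quantum numbers obeys (1.5) (Section 4).

## 2 Eigenvalues of the $A_2^{(2)}$ loop model

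Let $W_\ell$ be the span of the link states on $N$ sites with vacancies, arcs and $\ell$ defects. Joining two defects gives zero.

Colours are described by an idempotent blob $b$, the projector on colour 1 [19]. A blobbed loop has weight $n_1$, and $b=1$ on a defect. We write $V_\ell$ for the space in which arcs exposed to the right boundary may carry a blob. When $n_1=n$, setting $b=1$ makes $W_\ell$ a quotient of $V_\ell$. Throughout, $M=N-\ell$.

### 2.1 Local relations

The operator $R(x)$ on two adjacent strands has the following weights, numbered as in [5].

| Tile | Weight |
|---|---|
| empty | $\rho_1=\sin x\sin(3\lambda-x)+\sin2\lambda\sin3\lambda$ |
| one line stays | $\rho_2=\sin2\lambda\sin(3\lambda-x)$ |
| cup alone or cap alone | $\rho_4=\sin2\lambda\sin x$ |
| one line hops | $\rho_6=\sin x\sin(3\lambda-x)$ |
| two lines stay | $\rho_8=\sin(2\lambda-x)\sin(3\lambda-x)$ |
| cup and cap | $\rho_9=-\sin x\sin(\lambda-x)$ |

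We use these known properties [10,11]. The operator $R$ satisfies the Yang–Baxter equation, a quarter turn sends $x$ to $3\lambda-x$, and $R(x)R(-x)=\rho_8(x)\rho_8(-x)$. If $Y$ is the honeycomb vertex, splitting one strand into two, then $R(2\lambda)\propto YY^\dagger$ and
$$Y^\dagger_{12}R_{23}(x+\lambda)R_{12}(x-\lambda)\propto R(x)Y^\dagger_{23}, \tag{2.1}$$
together with its mirror image.

The reflection matrix $K(x)$ is that of [7], reparametrised. It equals $\beta_0$ on a vacancy and $\beta=\beta_1b+\beta_2(1-b)$ on a line, where
$$\beta_0=\sin(x-\mu+\alpha)\sin(x-\mu-\alpha),\qquad \beta_{1,2}=-\sin(x+\mu\mp\alpha)\sin(x-\mu\mp\alpha). \tag{2.2}$$
On the left boundary we set $b=1$. A loop carrying $\beta$ has weight
$$\bar\beta=n_1\beta_1+n_2\beta_2=\cos4\lambda\cos\lambda-\cos2\alpha\cos(2x-4\lambda).$$
The product $K(x)K(-x)$ is a scalar. We need four further relations. We write them in components, each of which is a trigonometric identity checked by expansion.

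*Reflection equation.* With $\rho=\rho(x-y)$, $\rho'=\rho(x+y)$ and $\tilde\beta=\beta(y)$,
$$(\rho_2\rho_6'\beta_0+\rho_6\rho_2'\beta)\tilde\beta=(\rho_6\rho_2'\beta_0+\rho_2\rho_6'\beta)\tilde\beta_0,$$
$$(\rho_1\rho_4'\beta_0+\rho_4\rho_8'\beta+\rho_4\rho_9'\bar\beta)\tilde\beta=(\rho_4\rho_1'\beta_0+\rho_8\rho_4'\beta+\rho_9\rho_4'\bar\beta)\tilde\beta_0,$$
and $(\rho_8\rho_9'\beta_i+\rho_9\rho_8'\beta_j+\rho_9\rho_9'\bar\beta+\rho_4\rho_4'\beta_0)\tilde\beta_j$ is symmetric in $i,j\in\{1,2\}$.

*Boundary crossing.* With $\rho=\rho(2x)$, $\beta'=\beta(3\lambda-x)$ and $g_0=\sin(6\lambda-2x)\sin(2x-\lambda)$,
$$\rho_1\beta_0'+\rho_2\bar\beta'=g_0\beta_0,\qquad \rho_2\beta_0'+\rho_8\bar\beta'+\rho_9\beta'=g_0\beta. \tag{2.3}$$

*Boundary fusion.* With $K$ acting on the right strand,
$$Y^\dagger K(x+\lambda)R(2x)K(x-\lambda)=g_1K(x)Y^\dagger. \tag{2.4}$$
Writing $\rho=\rho(2x)$ and $\beta^\pm=\beta(x\pm\lambda)$, we have $g_1=\beta_0^-\sin(3\lambda-2x)\sin(2x+2\lambda)$. The components are
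$$\beta_0^-(t\rho_1\beta_0^++\rho_4\bar\beta^+)=g_1t\beta_0,\qquad \beta^-(t\rho_4\beta_0^++\rho_8\beta^++\rho_9\bar\beta^+)=g_1\beta_0,$$
$$\beta_0^-(\rho_2\beta_0^++\rho_6\beta^+)=\beta^-(\rho_6\beta_0^++\rho_2\beta^+)=g_1\beta.$$

*Crossed fusion, for O and Sp.* Take $\rho=\rho(2\omega+\lambda)$, $\beta=\beta(2\lambda-\omega)$, $\beta'=\beta(\lambda-\omega)$ and $\beta''=\beta(\omega)$. Then
$$\begin{pmatrix}t\rho_1\beta_0+n\rho_2\beta_1\\ \rho_6\beta_0+\rho_4\beta_1\\ \rho_4\beta_0+\rho_6\beta_1\\ t\rho_2\beta_0+(n\rho_8+\rho_9)\beta_1\end{pmatrix}\propto\begin{pmatrix}t\beta_0'\beta_0''\\ \beta_1'\beta_1''\\ \beta_1'\beta_0''\\ \beta_0'\beta_1''\end{pmatrix}. \tag{2.5}$$

### 2.2 Sklyanin transfer matrix

Add a strand 0 on the left, let $R_j$ act on strands $j-1,j$, and let ${\rm tr}_0$ close strand 0. Define
$$D(x)={\rm tr}_0\,K^l(3\lambda-x)\,R_1(x-\omega_1)\cdots R_N(x-\omega_N)\,K^r(x)\,R_N(x+\omega_N)\cdots R_1(x+\omega_1). \tag{2.6}$$
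By the standard argument [20], the Yang–Baxter, reflection, unitarity and crossing relations imply that the $D(x)$ commute and that $D(3\lambda-x)=D(x)$. Conjugation by $R$ exchanges neighbouring $\omega_j$, and conjugation by $K^r$ reverses $\omega_N$.

Put $v=x-3\mu$. A joint eigenvalue $\Lambda(v)$ is a polynomial in $\cos2v$ of degree at most $2N+2$. We need three facts about it.

**Operator identities.** Unitarity shows that $D(0)$ and $D(\pi/2)$ are scalars. For the latter, $K(\pi/2)$ is proportional to the occupation parity, and $x\to x+\pi$ conjugates $R$ by the parity of the auxiliary strand.

For $\omega=\omega_j$ we also have the loop form of the identities of [10]:
$$D(\omega)D(\omega+3\lambda)\propto1,\qquad D(\omega)D(\omega+2\lambda)\propto D(\omega+\lambda). \tag{2.7}$$
All these scalar factors are independent of the sector.

To prove (2.7) we may take $j=1$. Let $U(x)$ be the part of (2.6) between the two factors $R_1$. It inherits unitarity from $K^r$. It also inherits (2.4), by (2.1) and the Yang–Baxter equation. From (2.3),
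$$D(\omega)\propto U(\omega)K^l(\omega),\qquad D(-\omega)\propto K^l(-\omega)U(-\omega),$$
which gives the first identity. Applying (2.4) to $U$ gives
$$D(\omega+2\lambda)D(\omega)\propto{\rm tr}_0\bigl[K^l(\lambda-\omega)\,Y\,U(\omega+\lambda)\,Y^\dagger\bigr]K^l(\omega).$$
In $D(\omega+\lambda)$, split $R_1(\lambda)$ into two honeycomb vertices. Both diagrams then contain $YU(\omega+\lambda)$. Their remaining three-legged parts are the two sides of (2.5), so the second identity follows.

**Reference eigenvalue.** Put $\xi_{l,r}=\alpha_{l,r}-3\mu$, $\Xi=\xi_l+\xi_r$ and
$$B(y)=\sin(y-\xi_l)\sin(y-\xi_r),\qquad F(y)=\prod_{j=1}^N\sin(y-\omega_j)\sin(y+\omega_j).$$
For $\ell=N$ the eigenvalue is $\Lambda^{\rm ref}=f_1+f_2+f_3$, where $f_3(v)=f_1(-v)$ and
$$\begin{aligned}f_1&=-\frac{\sin(2v-3\lambda)\sin(2v+2\lambda)}{\sin(2v+\lambda)\sin2v}\,B(v+\mu)B(v-\mu)\,F(v-\mu)F(v-3\mu),\\ f_2&=\frac{\sin(2v+3\lambda)\sin(2v-3\lambda)}{\sin(2v+\lambda)\sin(2v-\lambda)}\,B(v-\mu)B(-v-\mu)\,F(v+3\mu)F(v-3\mu).\end{aligned}\tag{2.8}$$

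To see this, build the double row from the right. Let $w_0$ be its weight with the auxiliary strand vacant, $w_1$ the coefficient of the identity with that strand occupied, and $\bar w$ the weight when the occupied strand is closed. Initially these are $\beta_0,\beta_1,\bar\beta$. With $\rho_{ij}=\rho_i(x+\omega)\rho_j(x-\omega)$, a new column gives
$$w_1\to\rho_{88}w_1,\qquad w_0\to\rho_{66}w_0+\rho_{22}w_1,$$
$$\bar w\to\rho_{99}\bar w+\rho_{44}w_0+(n\rho_{88}+\rho_{89}+\rho_{98})w_1.$$
The three combinations
$$w_1,\qquad \tilde w=w_0-\frac{\rho_2(2x)}{\rho_8(2x)}w_1,\qquad \bar w-\frac{\sin2\lambda}{\sin(4\lambda-2x)}\tilde w-\Bigl(n+\frac{\rho_9(2x)}{\rho_8(2x)}\Bigr)w_1$$
are therefore multiplied by $\rho_{88}$, $\rho_{66}$ and $\rho_{99}$.

On closing with $K^l$, the first yields $f_1$ by (2.3). The second starts as $\sin(2v+3\lambda)\sin(v-\mu-\xi_r)\sin(v+\mu+\xi_r)/\sin(2v+\lambda)$. Its coefficient is the same function of $-v$ and $\xi_l$, which yields $f_2$. Crossing symmetry fixes the third term.

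**Leading coefficient.** Put $\chi_d=2\lambda+2\Xi+4\lambda(N-d)$. For generic parameters, every eigenvalue on $V_\ell$ satisfies
$$\Lambda(v)/f_2(v)\to1-2\cos\chi_M\qquad(v\to-i\infty). \tag{2.9}$$
Indeed, the leading coefficient of $D$ is independent of the $\omega_j$, so it commutes with every $R$ and $K^r$ acting on the sites. These operators generate $V_\ell$ from a state without arcs. Such a state is an eigenvector of the leading coefficient, because $\rho_2$ and $\rho_4$ are subleading. Each vacancy contributes the same factor as it does to $f_2$. Hence (2.9) reduces to the case $N=\ell$, where it follows from (2.8).

### 2.3 Eigenvalue expression for all eigenstates

For a polynomial $Q$ in $\cos2y$, define
$$\begin{aligned}P(v)={}&\Lambda(v)Q(v+\mu)Q(v-\mu)-f_1(v)Q(v+5\mu)Q(v-\mu)\\&-f_2(v)Q(v+3\mu)Q(v-3\mu)-f_3(v)Q(v-5\mu)Q(v+\mu).\end{aligned}\tag{2.10}$$
The poles of the $f_i$ cancel here just as they do for $Q=1$, so $P$ is a polynomial. The equation $P=0$ is the eigenvalue expression of [5]. An ansatz of this form with free boundary parameters appears in [10].

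We solve it through a linear equation. Put
$$C(y)=\sin(2y-4\lambda)\sin(2y+\lambda)\sin(2y+2\lambda)\,B(y-\lambda)F(y-2\lambda),$$
$$\begin{aligned}A(y)=C(y)f_1(y+\mu)={}&-\sin(2y-4\lambda)\sin(2y-2\lambda)\sin(2y+3\lambda)\\&\times B(y+\lambda)B(y)B(y-\lambda)\,F(y)F(y-\lambda)F(y-2\lambda),\end{aligned}$$
$$E(y)=C(y)\Lambda(y+\mu)Q(y+\lambda)-A(y)Q(y+3\lambda)-(y\to-y). \tag{2.11}$$
From (2.8),
$$C(y)f_2(y+\mu)=C(-y)f_1(y-\mu), \tag{2.12}$$
and hence
$$Q(y)E(y)=C(y)P(y+\mu)-C(-y)P(y-\mu). \tag{2.13}$$

**Proposition 1.** *For every joint eigenvalue on $V_\ell$ or $W_\ell$ there is a nonzero $Q$ of degree at most $M$ with $E=P=0$.*

*Proof.* We construct $Q$ by interpolation, in the spirit of [21]. First take $\pi,\lambda,\alpha_r,\omega_1,\dots,\omega_N$ generic and rationally independent, and let $\deg Q\le2N$. Then $E/\sin2y$ has degree at most $5N+5$ in $\cos2y$. Put $\Gamma(y)=C(y)\Lambda^{\rm ref}(y+\mu)$. By (2.13) with $Q=1$, the function $\Gamma-A$ is even.

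Six zeros of $E$ are automatic. At $y=\lambda,\ 2\lambda,\ \lambda+\frac\pi2,\ 2\lambda+\frac\pi2$, the surviving terms involve a single value of $Q$ and only the scalars $D(0),D(\pi/2)$. They cancel as they do for the reference state. Next, $K^l(3\lambda-x)$ vanishes at $x=\xi_l$, so $\Lambda(\pm(\xi_l+\mu))=0$. Every term of $E$ therefore vanishes at $y=\xi_l$ and at $y=\xi_l+\lambda$.

Now fix $\omega=\omega_j$. By (2.7), the ratio $\Lambda/\Lambda^{\rm ref}$ takes values of the form $s,\ sm,\ m,\ 1/s$ at $\omega-3\mu,\ \omega-\mu,\ \omega+\mu,\ \omega+3\mu$. Using the zeros of $F$, each of $E(\omega)$ and $E(\omega\pm2\lambda)$ is a multiple of $Q(\omega+\lambda)-sQ(\omega-\lambda)$. Moreover,
$$sE(\omega+\lambda)=\Gamma(\omega+\lambda)Q(\omega+2\lambda)-\Gamma(-\omega-\lambda)\,smQ(\omega)+A(-\omega-\lambda)\,sQ(\omega-2\lambda),$$
$$-E(\omega-\lambda)=A(\omega-\lambda)Q(\omega+2\lambda)-\Gamma(\omega-\lambda)\,smQ(\omega)+\Gamma(\lambda-\omega)\,sQ(\omega-2\lambda).$$
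In each line the three coefficients sum to zero. The lines are thus proportional provided
$$\Gamma(\lambda+\omega)\Gamma(\lambda-\omega)=A(\omega-\lambda)A(-\omega-\lambda).$$
By (2.12), $\Gamma(\lambda\pm\omega)=C(-\lambda\mp\omega)f_2(\omega\pm\mu)$. The condition becomes $f_2(\omega+\mu)f_2(\omega-\mu)=f_1(\omega-\mu)f_1(-\omega-\mu)$, which follows from (2.12) at $y=\pm\omega$.

Hence $2N$ linear conditions on the $2N+1$ coefficients of $Q$ produce $5N$ further zeros. Some $Q\neq0$ therefore has $E=0$.

If $P$ were nonzero, of degree $d'$, the leading terms of (2.13) would give $6\lambda+2\Xi+8N\lambda-2\lambda d'\equiv\pi\pmod{2\pi}$. Independence excludes this, so $P=0$. If $d=\deg Q$, the leading term of (2.10) and (2.9) give $\cos\chi_d=\cos\chi_M$. Thus $d=M$.

For other parameters we take limits. The joint spectrum of commuting matrices is continuous, and normalised polynomials of degree at most $M$ form a compact set. The result passes to the quotient $W_\ell$. ∎

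We call $Q$ *unique* if $E=0$ has only one solution of degree at most $M$, up to scale. By (2.13), a solution of degree $d$ must satisfy
$$(\cos\chi_d-\cos\chi_M)(1+e^{-i\chi_d})=0.$$
For O and Sp boundaries, $\chi_d=4\lambda(N-d+1)+(q-1)\pi$. If $\lambda/\pi$ is irrational, this excludes $d<M$, so $Q$ is unique for all $\omega_j$.

## 3 Root distribution for the leading eigenvalues

As in the work of Yang and Yang [22], we follow a simple Perron–Frobenius eigenvalue as the parameters vary. Our paths start from the one-dimensional case $N=\ell$.

### 3.1 Continuation of the roots

Write $Q(y)=\prod_j(\cos2y-\cosh2u_j)$, and let $Q_k$ omit the $k$th factor. Put
$$H(y)=B(y)F(y-\lambda)Q_k(y+2\lambda)Q_k(y-\lambda).$$
At $y=\pm iu_k$, $P(y-\mu)$ is a nonzero constant times $C(y)[H(y)-H(-y)]/\sin2y$. Unless $C(y)$ and $C(-y)$ both vanish, we obtain the Bethe equation
$$\frac{H(y)-H(-y)}{\sin2y}=0. \tag{3.1}$$

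For $u>0$ let $\phi(u,a)=2\arg\sin(a+iu)$, continuous in $a$ and zero at $a=\pi/2$. For $0<a<\pi$ this is the odd function $2\arctan(\cot a\tanh u)$. We have $\phi(\infty,a)=\pi-2a$. For $|a|<\pi$, the limit $\phi(0^+,a)$ is $0$, $\pi$ or $2\pi$ according as $a$ is positive, zero or negative.

With $\theta(u)=\phi(u,2\lambda)-\phi(u,\lambda)$, define the counting function
$$Z(u)=\sum_a\phi(u,a)+\theta(2u)-\sum_{j=1}^M\bigl[\theta(u-u_j)+\theta(u+u_j)\bigr], \tag{3.2}$$
where $a$ runs over the $2N+2$ numbers $\lambda\pm\omega_j,\ \xi_l,\ \xi_r$. For $u_k>0$, (3.1) says that $Z(u_k)\in2\pi\mathbb Z$. Call $Q$ *regular* if it has degree $M$ and
$$0<u_1<\dots<u_M,\qquad Z(u_k)=2\pi k. \tag{3.3}$$

All the $a$ will lie in $(0,\pi)$, except in Sections 3.2 and 4.4. There $\lambda<\pi/6$, and one of them, $a_*$, enters $(-\mu,0]$. When $a_*<0$ we also call $Q$ regular if $u_1=iy$ with $0\le y<\mu$ and (3.3) holds for $k\ge2$.

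In both exceptional cases $C$ has no zero on $[0,\mu]$. Also, for $k=1$ we have $H(y)=\sin(y-a_*)\tilde H(y)$, where $\tilde H$ has no zero on $[-\mu,\mu)$ and $\tilde H(\mu)=0$. So (3.1) gives two barriers:
$$u_1\ne i\mu,\qquad\text{and}\qquad u_1\notin i[0,\mu]\ \text{ if }a_*=0. \tag{3.4}$$

Finally, put
$$\Delta=(\ell+1)\pi g-2\Xi=\pi\bigl[g(\ell+\tfrac32)-q\bigr].$$

**Proposition 2.** *Let the parameters and a real joint eigenvalue vary analytically along a segment on which $\Delta>0$. If $Q$ is unique and regular at one point, then every point has a regular solution of $P=0$. It is unique except at finitely many points.*

*Proof.* The linear map $Q\mapsto E$ is analytic along the segment, and has a kernel everywhere by Proposition 1. The kernel is therefore one-dimensional outside a finite set. Cramer's rule, with common zeros removed, gives a continuous nonzero real $Q$ along the segment. It satisfies $P=0$ by continuity.

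Regularity is an open condition, because simple real roots in $\cos2y$ stay real and the integers $Z(u_k)/2\pi$ cannot jump. If $u_1$ passes through 0 onto the real axis, then $a_*<0$ and $Z(0^+)=2\pi$, so its quantum number is 1.

Regularity is also closed. Two positive roots cannot meet, since their values of $Z$ differ. The value of $Z(0^+)$ prevents $u_2\to0$. It also prevents $u_1\to0$ when all $a$ are positive. The remaining finite limits are handled by (3.4).

Suppose exactly $m\ge1$ roots tend to infinity. Add their equations, using that $\theta$ is odd and $\theta(\infty)=-2\lambda$. The limit is $\Delta+(m-1)(\pi-2\lambda)=0$, which is impossible. ∎

### 3.2 Adding a column

Fix $\lambda=\lambda_0\in(\pi/8,\pi/6)$ with $\lambda_0/\pi$ irrational, and take the right boundary to be O. We show by induction on $N$ that the Perron–Frobenius vector of $D(3\mu)$ at $\omega_j=0$ has regular $Q$. For $N=\ell$ we have $Q=1$.

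For the inductive step, keep $\omega_1=\dots=\omega_{N-1}=0$ and lower $\omega_N$ from $3\mu$ to 0. Thus $a_*=\lambda-\omega_N$. Varying the angle of a boundary column was used for self-avoiding walks in [23].

Up to a scalar, $K^r(3\mu)$ is the projector on a vacancy, so the last column never uses $\rho_8$ or $\rho_9$. Likewise $K^l(3\mu)$ is proportional to $(1,0)$ for O and to $(\cos3\lambda,1)$ for Sp. Hence $D(3\mu)$ is a multiple of a nonnegative matrix. For $\omega_N<3\mu$ it contains every hop, creation and annihilation on neighbouring sites, so it is irreducible.

At $\omega_N=3\mu$, the image of $D(3\mu)$ has site $N$ vacant. With that site vacant at both ends, the last column replaces $(\beta_0,\beta_1)$ by
$$(\rho_{11}\beta_0+n\rho_{44}\beta_1,\ \rho_{22}\beta_0+\rho_{66}\beta_1)=\rho_8(v)\rho_8(-v)\,(\beta_0,\beta_1).$$
The leading eigenvalue is therefore still simple, and $\Lambda^{(N)}=\rho_8(v)\rho_8(-v)\Lambda^{(N-1)}$. Term-by-term substitution in (2.10) gives
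$$Q^{(N)}(y)=(\cos2y-\cos\lambda)\,Q^{(N-1)}(y).$$
The new column and the new root $u_1=i\mu$ together add exactly $2\pi$ to $Z$. The old roots thus have quantum numbers $2,\dots,M$.

It remains to check that $u_1=iy$ has $y<\mu$ when $\omega_N=3\mu-\eta'$ with $\eta'>0$ small. The value $y=\mu$ is excluded by (3.4). If $y=\mu+\eta$ with $\eta>0$ small, then $C(-y)\ne0$, so $|H(-y)/H(y)|=1$. The factors from $a_*$ and $\xi_r$ contribute
$$\frac{\sin(\eta+\eta')}{\sin\eta}\cdot\frac{\sin(\lambda+\eta)}{\sin(\lambda+\eta-\eta')}>1.$$
At $\eta=\eta'=0$, a real root with $X=\cosh2u_j$ contributes
$$\frac{(X-\cos3\lambda)^2}{(X-\cos5\lambda)(X-\cos\lambda)}\ge\frac{\sin^23\mu}{\sin^25\mu}.$$
So the factors other than those from $a_*$ and $\xi_r$ tend to a product of at least
$$\frac{\sin3\lambda\cos\lambda}{\sin2\lambda}\Bigl(\frac{\sin3\mu}{\sin\mu}\Bigr)^{2N-2}\Bigl(\frac{\sin3\mu}{\sin5\mu}\Bigr)^{2M-2}>1.$$
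Here we used $\lambda<\pi/6$, $M\le N$ and $\sin^23\mu>\sin\mu\sin5\mu$. This is a contradiction. Hence $Q$ is regular for small $\eta'$, and Proposition 2 completes the induction.

### 3.3 Ordinary and mixed boundaries

Next take $\omega_j=(-1)^{j+1}w$ and raise $w$ from 0 to $\mu$. The matrix $D(3\mu)$ stays nonnegative and irreducible, up to a scalar, so $Q$ stays regular.

As in [4], $R(0)\propto1$ and (2.3) give $D(w)=f_1(w-3\mu)T(w)$. Here $T(w)$ is the diagonal-to-diagonal transfer matrix built from $R(2w)/\rho_8(2w)$ and $K(w)/\beta_1(w)$, and $T(\mu)=T$. The irreducible nonnegative matrix $T$ commutes with $D(3\mu)$, so the two share their Perron–Frobenius vector.

From now on $w=\mu$. Varying $\lambda$, Proposition 2 gives a regular $Q$ whenever $\Delta>0$. This covers O–O on $(\pi/8,3\pi/8)$ and Sp–O on $(\pi/8,\pi/4)$.

To recover $\Lambda_\ell$, continue it to an eigenvalue of $T(w)$ and let $w\to\mu$ in $P(w-3\mu)/f_1(w-3\mu)=0$. Where $Q$ is unique and $\lambda\ne\pi/3$, this gives
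$$\Lambda_\ell=\frac{Q(3\mu)}{Q(\mu)}=\prod_{j=1}^M\frac{\cosh2u_j-\cos3\lambda}{\cosh2u_j-\cos\lambda}. \tag{3.5}$$
By continuity, (3.5) holds along the whole of this path and of each later one.

### 3.4 Anisotropic and special boundaries

Let $\ell\ge1$ and $N\ge2$. Join $(\lambda,\alpha_r)=(\pi/4,\pi/2)$, which is the O boundary at $n=2$, by a straight segment to a point of (1.3) with $\pi/8<\lambda<\pi/6$. Along it $\Delta>0$, and $n_1$ is analytic, including at the start.

After the start we have $n_1\ge0$, $t_\alpha>0$ and $0<r_\alpha<1$. The boundary acts on a line by $r_\alpha+(1-r_\alpha)b$, and a blobbed arc can be absorbed by the last defect. Hence $T$ is nonnegative and irreducible on $V_\ell$. To apply Proposition 2 we check two things at the start.

*The leading eigenvalue is simple.* For O–O boundaries, let $\iota:W_{m+2}\to W_m$ join the last two defects into an arc. Then $T\iota\ge\iota T$ entrywise, with some strict inequality. Pairing with the positive eigenvectors gives $\Lambda_{m+2}<\Lambda_m$.

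At the start $K^r$ contains no blob. Filtering $V_\ell$ by the number $k$ of blobbed arcs, and cutting those arcs, gives diagonal blocks $W_{\ell+2k}$. This proves simplicity when the left boundary is O.

When it is Sp, its vacancy weight is zero, so the first chain is fully occupied. The nonzero spectrum on $W_m$ is then that of the O–O strip of width $N-1$ in sectors $m\pm1$. The leading eigenvalue of sector $\ell-1$ is the largest and occurs once. In both cases the path of Section 3.3 reaches this point and supplies a regular $Q$.

*This $Q$ is unique.* At $\lambda=\pi/4$ we have $Q(y\pm3\lambda)=Q(y\mp\lambda)$, so
$$E(y)=G(y)Q(y+\lambda)-G(-y)Q(y-\lambda),\qquad G(y)=C(y)\Lambda(y+\mu)+A(-y).$$
At $v=-\lambda$, $f_1$ vanishes to order 1 or 2, while $f_2$ and $f_3$ vanish to order at least $N+2$. Since $Q$ has no real zero, $\Lambda$ vanishes there to order at most 2. So at $y=-3\mu$ the first term of $G$ has order at most $N+2$, whereas the second has order $2N+2$.

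Thus $G\not\equiv0$, and any other solution divided by $Q$ has period $\pi/2$. Its poles can only lie on ${\rm Re}\,y\in\pi\mathbb Z$, so it has none. Being bounded, it is constant.

Proposition 2 now gives regular roots for the boundaries (1.3). At $\lambda=\lambda_0$ and $\alpha_r=\pi/2+2\lambda_0$, the map $b\to1$ sends the Perron–Frobenius vector of $V_\ell$ to that of $W_\ell$. There $Q$ is unique. Varying $\lambda$ once more gives regular roots for Sp–Sp on $(\pi/8,\pi/4)$ whenever $\Delta>0$.

## 4 Analysis of the Bethe ansatz equations

Assume (3.3), and put $u_0=0$ and $u_{-j}=-u_j$. Define
$$z=\frac Z{2\pi},\qquad k=\frac{\theta'}{2\pi},\qquad \nu(u)=\frac12\sum_{j=-M}^M{\rm sgn}(u-u_j),\qquad s=\nu-z.$$
Equation (3.2) becomes
$$z=\frac{Np+\Phi}{2\pi}-k*\nu, \tag{4.1}$$
where
$$p=\phi(u,\mu)+\phi(u,3\mu),\qquad \Phi=\phi(u,\xi_l)+\phi(u,\xi_r)+\theta(u)+\theta(2u).$$
The Bethe equations and the value of $Z(\infty)$ give
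$$s(u_j^\pm)=\pm\tfrac12,\qquad s_\infty:=s(+\infty)=-\tfrac12\bigl[g(\ell+1)-q\bigr]. \tag{4.2}$$

### 4.1 A bound uniform in $N$

We first show that $\|k\|_1<1$. The sign of $k$ is that of $(2\cos2\lambda-1)\cosh2u-1$. For $\lambda\ge\pi/6$ it is negative, and $\|k\|_1=2\lambda/\pi$. For $\lambda<\pi/6$ it changes once on $u>0$. In that case $\tan2\lambda/\tan\lambda\le3$ gives $|\theta|\le\pi/3$, so $\|k\|_1\le2/3$.

With $\hat f(x)=\int e^{ixu}f(u)\,du$, the transform of $\phi'(u,a)$ is $2\pi\sinh[(\frac\pi2-a)x]/\sinh\frac{\pi x}2$. Hence
$$1+\hat k(x)=\frac{(2\cosh\lambda x-1)\sinh[(\frac\pi2-\lambda)x]}{\sinh\frac{\pi x}2},\qquad 1+\hat k(0)=\frac g2. \tag{4.3}$$
Define $J$ by $1+\hat J=(1+\hat k)^{-1}$, and put
$$2\pi\sigma=p+J*p,\qquad 2\pi\tau=\Phi+J*\Phi.$$
The transforms of $J$ and $\tau'$ are analytic and exponentially decreasing in a strip. So $J$, $\tau'$ and all their derivatives decay exponentially. With $\gamma=\pi/3\lambda$, Fourier inversion gives the root density
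$$\sigma'(u)=\frac1{3\lambda}\Bigl[\frac1{\cosh\gamma u}+\frac{2\cosh\gamma u}{4\cosh^2\gamma u-3}\Bigr]>0. \tag{4.4}$$

Let $w=\nu-N\sigma$. Then (4.1) reads $w=s-k*w+\Phi/2\pi$. Since $w$ decreases between roots, the supremum of $|w|$ is approached at a root or at $\pm\infty$. At those points $s$ is known from (4.2). Therefore
$$(1-\|k\|_1)\|w\|_\infty\le\max(\tfrac12,|s_\infty|)+\|\Phi\|_\infty/2\pi.$$
Thus $w$ and $s$ are bounded independently of $N$. Solving (4.1) gives
$$z=N\sigma+\tau+J*s, \tag{4.5}$$
so every derivative of $z-N\sigma$ is also bounded independently of $N$.

### 4.2 Bulk and surface free energies

Let $\varepsilon(u)=\log[(\cosh2u-\cos3\lambda)/(\cosh2u-\cos\lambda)]$ and $e=\varepsilon+J*\varepsilon$. Then
$$\hat e(x)=\frac{2\pi\sinh\lambda x}{x\cosh3\mu x},\qquad e(u)=\log\frac{2\cosh\gamma u+\sqrt3}{2\cosh\gamma u-\sqrt3}.$$
By (3.5), $2\log\Lambda_\ell=\int\varepsilon\,d\nu-\varepsilon(0)$. Integrating by parts and using (4.5), we obtain the exact formula
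$$\log\Lambda_\ell=\frac N2\int\varepsilon\sigma'+\frac1{4\pi}\int e\,\Phi'-\frac{\varepsilon(0)}2-\frac12\int e's. \tag{4.6}$$
The first three terms equal $-Nf_\infty-f_S(\alpha_l)-f_S(\alpha_r)$, where
$$f_\infty=-\int_{-\infty}^\infty\frac{\sinh[(\frac\pi2-\lambda)x]\sinh\lambda x}{x\sinh\frac{\pi x}2\,(2\cosh\lambda x-1)}\,dx, \tag{4.7}$$
$$f_S(\alpha)=\frac{\varepsilon(0)}4-\frac1{8\pi}\int_{-\infty}^\infty\hat e(x)\bigl[\hat k(x)+\hat k(\tfrac x2)\bigr]dx-S(\alpha-3\mu), \tag{4.8}$$
$$S(\xi)=\frac1{4\pi}\int_{-\infty}^\infty\hat e(x)\frac{\sinh[(\frac\pi2-\xi)x]}{\sinh\frac{\pi x}2}\,dx\qquad(-\mu<\xi<\pi+\mu).$$
We record two identities, both from the addition formula for $\sinh$:
$$S(\xi)-S(\xi+\pi)=e(i\xi)\qquad(|\xi|<\mu), \tag{4.9}$$
$$f_S(\pi-\alpha)-f_S(\alpha)=\int_{-\infty}^\infty\frac{\sinh\lambda x\,\sinh[(\frac\pi2-\alpha)x]}{x\sinh\frac{\pi x}2}\,dx=\log r_\alpha. \tag{4.10}$$

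### 4.3 Central charge and scaling dimensions

To evaluate the last term of (4.6), we pair $s$ with $z'$ and use the antisymmetry of $J'$. This idea underlies the dilogarithm method [12] and the distributional method [8]. The bound of Section 4.1 lets us control every error.

Put $L=(2\gamma)^{-1}\log N$. On $|u|\le L+2$, (4.4) and (4.5) give $z'\ge{\rm const}\cdot N^{1/2}$ and $|z^{(m)}|\le C_mz'$ for large $N$. Since $s$ is bounded, there is a root in $(L+1,L+2)$. Hence $s=\frac12-\{z\}$ on $|u|\le L+1$, where braces denote the fractional part.

Both $s$ and $s^2-\frac1{12}$ are therefore periodic functions of $z$ with mean zero on this interval. For smooth $f$ supported there, $m$ integrations by parts give
$$\Bigl|\int fs\Bigr|+\Bigl|\int f\,(s^2-\tfrac1{12})\Bigr|\le C_mN^{-m/2}\sum_{i\le m}\|f^{(i)}\|_1. \tag{4.11}$$

Let $\psi$ be a translate of a fixed smooth step, rising from 0 to 1 on $[L,L+1]$. Write $s=s_++s_0+s_-$ with $s_\pm(u)=\psi(\pm u)s(u)$. The explicit formulae show that $e'=-\pi\zeta\sigma'+O(e^{-3\gamma u})$ as $u\to\infty$. Since $e's$ is even, (4.11) gives
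$$-\frac12\int e's=\pi\zeta\int\sigma's_++O(N^{-3/2}). \tag{4.12}$$
By (4.5),
$$N\int\sigma's_+=\int z's_+-\int\tau's_+-\int s_+\,(J'*s). \tag{4.13}$$
We take the three terms in turn.

The function $s^2$ is continuous by (4.2), and $z's=-(s^2/2)'$ between roots. Using (4.11),
$$\int z's_+=-\frac{s_\infty^2}2+\frac12\int\psi's^2=\frac1{24}-\frac{s_\infty^2}2+O(N^{-1}).$$

The second term is $O(N^{-\delta})$, because $\tau'$ decays exponentially.

In the third term, $s_0$ contributes $O(N^{-1})$ by (4.11), and $s_-$ contributes $O(N^{-\delta})$ by the decay of $J'$. For the rest, write $s_+=s_\infty\mathbf 1_{u>0}+f$ with $f$ bounded and integrable. Since $J'$ is odd, the term quadratic in $f$ vanishes and the two cross terms cancel. So
$$\int s_+\,(J'*s_+)=\tfrac12\hat J(0)s_\infty^2.$$

As $1+\hat J(0)=2/g$, we conclude that
$$-\frac12\int e's=\frac{\pi\zeta}N\Bigl(\frac1{24}-\frac{s_\infty^2}g\Bigr)+O(N^{-1-\delta}). \tag{4.14}$$
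By (4.2) and (1.4), the bracket equals $c/24-h_{\ell+1,q}$.

The estimates are uniform for $\pi/8\le\lambda\le3\pi/8$ and for $\xi_l,\xi_r$ in compact subsets of $(0,\pi)$. The spectral radius is continuous, so (1.5) extends to the endpoints left out in Section 3, including $n=0$ and $\Delta=0$. This proves cases (a) and (b).

### 4.4 The ground state at the special transitions

Let $\ell=0$. Exchanging the colours, $(b,\alpha_r)\to(1-b,\pi-\alpha_r)$, leaves $V_0$ and $D$ unchanged and divides $T$ by $r_{\alpha_r}$. We may therefore use Proposition 1 with $\xi_r$ replaced by
$$\xi=\pi-\alpha_r-3\mu\in(-\mu,\mu].$$
The right side of (3.5) then gains a factor $r_{\alpha_r}$. By (4.10), this factor converts $f_S(\pi-\alpha_r)$ back into $f_S(\alpha_r)$.

Join $(\lambda_0,\pi-2\lambda_0)$ by a segment to any point of (1.3) with $n_1>0$ and $\lambda<\pi/6$. Along it $\Delta>0$, and after the start $T$ is irreducible on $V_0$.

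At the start $n_1=0$. The states carrying a blob form a submodule, which is identified with $V_2$ by cutting the leftmost blobbed arc. The quotient is $W_0$ with an O boundary. By (a), (b) and (4.10), the leading eigenvalues of these two blocks have equal bulk and surface terms.

Let $q_l=1$ or 2 for a left boundary O or Sp. Then $2|s_\infty|$ equals $|g-q_l|$ in the quotient, and the larger number $g+2-q_l$ in the submodule. For large $N$ the leading eigenvalue is therefore simple and belongs to the quotient. Its $Q$ is regular and unique by Section 3.3, so Proposition 2 applies with $a_*=\xi$. There are three cases.

If $\xi>0$, Sections 4.1–4.3 apply unchanged.

If $\xi=0$, use the odd function $Z-\pi$. Omit $u_0$ from $\nu$, and omit $\phi(u,\xi)+\theta(u)$ from $\Phi$. Then (4.2) and the estimates are unchanged. The omissions contribute $e(0)/2=S(0)$ to (4.6), as required.

If $\xi<0$, use the odd function $\tilde Z=Z-2\pi$ with the roots $u_2,\dots,u_M$. In $\Phi$, replace $\phi(u,\xi)$ by $\phi(u,\xi+\pi)-\theta(u-u_1)-\theta(u+u_1)$. Section 4.1 still applies, with the same $s_\infty$, and
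$$\tilde Z=2\pi N\sigma+\Phi-\theta'*w.$$
For large $N$ it follows that $u_2=O(1/N)$ and $\tilde Z>0$ on $(0,u_2]$. So $u_1$ cannot be positive, and $u_1=iy$. The signs in (3.1) force $y<|\xi|$.

Equation (3.1) now reads $\tilde Z(iy)/iy=0$, that is,
$$\frac1y\log\frac{\sin(|\xi|+y)}{\sin(|\xi|-y)}=2\pi N\frac{\sigma(iy)}{iy}+O(1)\ge2\pi N\sigma'(0)+O(1).$$
The inequality follows from (4.4). Hence $|\xi|-y$ is exponentially small in $N$. In (4.6), the new terms of $\Phi$ together with $\varepsilon(u_1)$ contribute $S(\xi+\pi)+e(iy)$. By (4.9) this is $S(\xi)$ up to an exponentially small error. Section 4.3 applies as before.

The endpoints with $n_1=0$ follow by uniformity and continuity. Finally, consider Sp–Sp at $n=1$. Connectivity is irrelevant, so $\Lambda_0$ and $\Lambda_1$ are the leading eigenvalues for even and odd occupation. The bond weight on a special boundary chain is $(2-n)^{-1/4}=1$. Complementing the bonds of that chain exchanges the two parities and preserves weights. Thus $\Lambda_0=\Lambda_1$, and $h_{2,3}=0$ at $g=4/3$. This proves case (c).

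## 5 Discussion

We have obtained the surface energies, central charges and scaling dimensions directly from the loop transfer matrix, with a power-law bound on the remainder. Two consequences deserve mention.

At $n=0$, the nonempty states of $W_0$ form a quotient of $W_2$ under $\iota$. The theorem gives $\Lambda_2<\Lambda_0$ for large $N$, so $\Lambda_0$ is the weight of the empty configuration. The decay rate per period of a critical self-avoiding walk along the strip is therefore $\pi\zeta X_1/N+O(N^{-1-\delta})$, with
$$X_1=\tfrac58,\qquad\tfrac18,\qquad-\tfrac1{24}$$
when zero, one or two walls have the adsorption fugacity $1+\sqrt2$.

For an anisotropic boundary facing an ordinary one, write $n=2\cos\vartheta$ with $\vartheta=\pi-4\lambda$, and put $r\vartheta=2\alpha_r-\pi$. Then $n_1=\sin[(r-1)\vartheta]/\sin r\vartheta$, and case (c) gives the weight $h_{r,r}$, as predicted in [7].

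The theorem does not cover three sets of low sectors:

- $\ell=0$ on the dense branch with $n<1$;
- $\ell=0$ with a special boundary and $n>1$;
- $\ell=1$ for Sp–Sp with $n>(1+\sqrt5)/2$.

In these cases $\Delta<0$, and a root can pass through infinity. For example, Sp–O with $N=1$ and $\ell=0$ has $\cosh2u_1=\cos\lambda/(2\cos2\lambda-1)$, which is negative for $n>1$. Treating these sectors requires control of that complex root. We have also not treated $n<0$, where positivity is lost, and (1.5) does not by itself imply conformal invariance of the loops.
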